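\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\newcommand{\Rm}{\operatorname{Rm}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cY}{\mathcal Y}
\newcommand{\Sp}{\mathbb S}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\title{Canonical Ricci flow through singularities for warped products with high-dimensional fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove uniqueness and Lipschitz stability of Ricci flow through singularities for multiply warped products whose Einstein fibers have large dimension. Only upper bounds for the slopes of the warping functions and for the curvature of the base are required. There is no curvature sign, noncollapsing or canonical neighborhood assumption, and the singularities may be modeled on Ricci-flat cones or generalized cylinders. We construct flows satisfying these bounds in cohomogeneity one and two, and for thin warped products over any closed manifold. In particular, for large $p,q$, every $O(p+1)\times O(q+1)$-invariant metric on $\Sp^{p+q+1}$ and every $O(p+1)$-invariant metric on $\Sp^{p+2}$ has a canonical evolution through all of its singularities.
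\end{abstract}
\tableofcontents

\section{Introduction}

A Ricci flow on a closed manifold often becomes singular in one region while the rest of the manifold stays smooth. Surgery allows it to continue, at the price of a number of arbitrary choices. Perelman \cite{P} expected that these choices disappear in the limit, leaving a flow determined by the initial metric alone.

In dimension three, Kleiner and Lott \cite{KL} constructed such a limit, and Bamler and Kleiner \cite{BK} showed that it is unique. Haslhofer \cite{Has} extended the uniqueness theorem to higher-dimensional flows with the analogous neck and cap structure. Buttsworth, Hallgren and Zhang \cite{BHZ} then established well-posedness for all closed rotationally invariant initial data. Each of these results rests on the same description of the high curvature region: after rescaling it is almost nonnegatively curved, and apart from small closed components it consists of round necks and their caps.

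This description fails as soon as the symmetry is weakened. With two sphere factors there are singularities modeled on Ricci-flat cones, at which the curvature blows up at arbitrarily fast polynomial rates, as Stolarski \cite{St} showed. Over a base of dimension $k\ge2$ there are generalized cylinders $\mathbb R^k\times\Sp^n$; see \cite{IKMS} for their formation in warped products, and \cite{BL} for work toward surgery along them. Uniqueness itself can be lost. For $p,q\ge2$ with $p+q\le8$, Angenent and Knopf \cite{AK} found complete $O(p+1)\times O(q+1)$-invariant flows with many continuations past a conical singularity. For flows out of singular initial data, see also the constructions in \cite{Ca}, the uniqueness results in \cite{FLS}, and the nonuniqueness results in \cite{DOS}.

In this paper we show that, when the fibers have large dimension, the flow is canonical although its singularities are not classified. Fix closed Einstein manifolds $(F_i^{n_i},h_i)$, $1\le i\le l$, with $\Ric=(n_i-1)h_i$; unit spheres are the main example. Over a $k$-dimensional base with metric $g$, consider
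\begin{equation}\label{ansatz}
G=g+\sum_{i=1}^l\psi_i^2h_i,\qquad\text{and put}\qquad Z=\sum_{i=1}^l\frac{n_i-1}{\psi_i^2}.
\end{equation}
We work on the open set where no fiber has collapsed. Closed initial data and warped spacetimes are defined in Section 2.

\begin{defin}\label{tame}
Let $K\ge1$. A warped spacetime is a $K$-tame flow if for every $T<\infty$ there is a constant $A=A(T)\ge1$ such that the following hold on $\{t\le T\}$:
\begin{enumerate}[(T1)]
\item the sets $\{Z\le c\}$, $c<\infty$, are compact;
\item $\sum_in_i|\nabla\log\psi_i|^2\le A(1+Z)$;
\item $|\Rm_g|\le KZ+A$.
\end{enumerate}
\end{defin}

Condition (T1) says that the spacetime is incomplete only where a fiber collapses. Condition (T2) holds whenever the slopes $|\nabla\psi_i|$ are bounded. Condition (T3) concerns only the curvature of the base, so it is vacuous for $k=1$. Nothing is assumed about the number of singular times or the changes of topology.

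\begin{thm}[Uniqueness and stability]\label{unique}
For all $k,l,K$ there are $n_0,E<\infty$ such that the following hold if every $n_i\ge n_0$.
\begin{enumerate}[(i)]
\item Closed warped data admit at most one $K$-tame flow, up to isomorphism.
\item Consider two $K$-tame flows with the same constant $A(T)$, whose data are defined on the same base and differ by $\eta$ in $C^6$. In the coordinates of Proposition \ref{outflow},
\[
|g'-g|_g,\ |\log(\psi_i'/\psi_i)|\ \le\ C\eta(1+Z)^E
\]
at every point of the first flow where $t\le T$ and the right side is at most $\frac12$. Here $C$ depends only on $K$, $T$, $A(T)$, the dimensions and the data of the first flow.
\end{enumerate}
\end{thm}

To apply this theorem one needs flows for which $K$ is independent of both the data and the fiber dimensions. Our second result provides them.

\begin{thm}[Existence]\label{exist}
There are $K_0(l)$ and $n_0(k,l)$ such that, if every $n_i\ge n_0$, closed warped data $(B,g,\psi)$ admit a $K_0$-tame flow in each of the following cases:
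\begin{enumerate}[(a)]
\item $k=1$;
\item $k=2$, $B$ is orientable, and either $B\ne\Sp^2$ or some $\psi_i$ has a zero;
\item $k$ is arbitrary, $l=1$, $|\nabla\psi_1|\le1$, and $|\psi_1||\nabla^2\psi_1|+\psi_1^2|\Rm_g|\le n_1^{1/4}$.
\end{enumerate}
The constants $A(T)$ can be chosen uniformly along any smoothly convergent sequence of such data.
\end{thm}

Case (a) contains all closed doubly warped products over an interval or a circle with large fiber dimensions, and hence continues Stolarski's flows in those dimensions. Case (b) contains every $O(p+1)$-invariant metric on $\Sp^{p+2}$. Case (c) contains $g+\theta^2\psi^2h_1$ for any closed Riemannian manifold $(B,g)$, any smooth $\psi>0$, and all small $\theta>0$. No nondegeneracy is required of $\psi$.

\begin{thm}[Independence of the surgery]\label{surgery}
Let every $n_i\ge n_0(k,l,K)$, and let $\cB^j$ be warped spacetimes with the same closed data. Suppose that $\cB^j$ satisfies (T1)--(T3) on $\{Z\le L_j\}$, where $L_j\to\infty$ and the constants do not depend on $j$. Then the data admit a $K$-tame flow, and the whole sequence $\cB^j$ converges to it.
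\end{thm}

Thus it does not matter what is removed, inserted or changed in $\{Z>L_j\}$.

The proofs use a choice of worldlines. In the usual gauge, worldlines survive inside a cap whose scale may grow again, which is why the comparison maps of \cite{BK,BHZ} must be extended over caps. We instead use worldlines that drift toward the collapsed fibers. When the fibers have large dimension, $Z$ increases along these worldlines at a rate comparable to $Z^2$ wherever it is large. A high power of $Z$ then grows faster than the difference of two solutions can, and no boundary condition is needed. The new steps are as follows:
\begin{itemize}
\item we prove derivative estimates that are uniform in the fiber dimensions, and deduce global coordinates on every tame flow;
\item we compare two flows by a pointwise maximum principle, without a blow-up argument or an extension over caps;
\item we replace surgery by a smooth equation that has global solutions in the cases of Theorem \ref{exist}; and
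\item we bound the curvature of the base by a universal multiple of $Z$.
\end{itemize}
The gauge is that of List \cite{Li}, used for warped products in \cite{LS,IKMS}. Treating the difference of two Ricci flows as a PDE--ODE system is due to Kotschwar \cite{Ko}, and weighting it by a power of the scale comes from \cite{BK}.

The results have three limitations. We do not estimate $n_0$, although \cite{AK} indicates that some restriction on the dimension is necessary. Uniqueness is asserted only among tame warped flows. Finally, some restriction on the base is needed in Theorem \ref{exist}, because the base can become singular while the fibers stay large, as a small round $\Sp^2$ does.

\section{Preliminaries, definitions and notation}

\subsection{Notation and conventions}

The connection, curvature and norms are those of the base metric $g$, and $\Box=\partial_t-\Delta_g$. We use the sign convention in which $R_{abba}$ is a sectional curvature. For a symmetric $2$-tensor $H$ we put $(H\wedge H)_{abcd}=H_{ad}H_{bc}-H_{ac}H_{bd}$.

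Let $n=\min n_i$. Unless stated otherwise, constants denoted by $C$ or $C_m$ depend only on $k,l,K$ and the number of derivatives involved. In particular they do not depend on the $n_i$ or on the initial data. We increase $n_0$ finitely many times.

\subsection{Multiply warped metrics}

\begin{defin}
Closed warped data $(B,g,\psi)$ consist of a closed connected Riemannian $k$-manifold and smooth functions $\psi_1,\dots,\psi_l:B\to\mathbb R$ with $|\nabla\psi_i|=1$ on $\psi_i^{-1}(0)$. We put $B^\circ=\{\psi_1\cdots\psi_l\ne0\}$, and on $B^\circ$ we replace $\psi_i$ by $|\psi_i|$.
\end{defin}

Zeros are allowed in order to include singular orbits. For example, take a metric on the sphere in $\mathbb R^{n_1+1}\times\dots\times\mathbb R^{n_l+1}\times\mathbb R^{k+1-l}$ that is invariant under $\prod O(n_i+1)$. The principal isotropy group $\prod O(n_i)$ acts on the tangent spaces of the sphere factors by inequivalent irreducible representations, so the metric has the form \eqref{ansatz}. We take $B=\Sp^k$ to be the fixed set of this group and $\psi_i$ the signed radii. Then $B^\circ$ consists of finitely many copies of the space of principal orbits.

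We use the variables
\[
y_i=e^{-2u_i}=\frac{n_i-1}{\psi_i^2},\qquad V_i=\sqrt{n_i}\,du_i,\qquad V=(V_1,\dots,V_l),\qquad\cR=(\Rm,\nabla V).
\]
Thus $Z=\sum y_i$, the left side of (T2) is $|V|^2$, and
\begin{equation}\label{dy}
dy_i=-2n_i^{-1/2}y_iV_i.
\end{equation}
The factor $n_i^{-1/2}$ is the small parameter of the paper.

For closed data, $|V_i|^2\le2|\nabla\psi_i|^2y_i$. Near a zero of $\psi_i$, the leading term of $\nabla^{m+1}V_i$ has norm $(m+1)!\sqrt{n_i}\,|\nabla\psi_i|^{m+2}\psi_i^{-m-2}$. Consequently, for all sufficiently large $\Lambda\ge1$, depending on the data,
\begin{equation}\label{initial}
|V|^2\le4lZ+\Lambda,\qquad|\nabla^m\cR|\le C_m(Z+\Lambda)^{1+m/2}\quad(0\le m\le4)\qquad\text{on }B^\circ.
\end{equation}
One value of $\Lambda$ works for a $C^6$-neighborhood of the data. The second bound also holds for $m>4$, with constants depending on the data.

\subsection{Multiply warped Ricci flow}

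\begin{defin}
A warped spacetime is a $(k+1)$-manifold $\cB$ with a time function $t:\cB\to[0,\infty)$, boundary $\cB_0=t^{-1}(0)$, a vector field $\partial_t$ with $\partial_tt=1$, a metric $g$ on the time slices, and functions $\psi_i>0$, all smooth, such that
\begin{equation}\label{flow}
\partial_tg=-2\Ric+2\sum_iV_i\otimes V_i,\qquad\Box u_i=-y_i.
\end{equation}
It has data $(B,g,\psi)$ if its initial slice is $(B^\circ,g,\psi)$.
\end{defin}

Put $U=\sum n_iu_i$. The Ricci tensor of \eqref{ansatz} is
\[
\Ric_G=\Ric-\nabla^2U-\sum_iV_i\otimes V_i+\sum_i\big(y_i-\Delta u_i-\langle\nabla U,\nabla u_i\rangle\big)\psi_i^2h_i.
\]
Hence \eqref{flow} says exactly that $(\cB\times\prod F_i,G)$ is a Ricci flow spacetime in the sense of \cite{KL}, with time vector field $\partial_t+\nabla U$. Its heat operator acts on functions on $\cB$ as $\Box$.

Give $V_i$, $y_i$ and $\nabla^m\cR$ the weights $1$, $2$ and $m+2$. A \emph{polynomial of weight $w$} is a sum of metric contractions of products of these tensors, each of total weight $w$, with coefficients bounded in terms of $k,l,w$.

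\begin{lem}\label{evol}
Under \eqref{flow}, the time derivatives of $g$, $u_i$, $V_i$ and the connection are polynomials of weights $2,2,3,3$ in $y,V,\cR,\nabla\cR$. Moreover,
\begin{align}
\Box\nabla V_i&=\Rm*\nabla V_i-2\sum_j\langle V_i,V_j\rangle\nabla V_j+2\nabla(y_iV_i),\label{hess}\\
\Box\Rm&=\Rm*\Rm+2\sum_j\nabla V_j\wedge\nabla V_j,\label{curv}
\end{align}
and $\Box\nabla^m\cR$ is a polynomial of weight $m+4$ in $y,V,\cR,\dots,\nabla^m\cR$.
\end{lem}

\begin{proof}
We have $\partial_tu_i=n_i^{-1/2}\dv V_i-y_i$ and $\partial_tV_i=d\dv V_i+2y_iV_i$. Since $V_j$ is closed, the term $2V_j\otimes V_j$ in $\partial_tg$ contributes $2\nabla_aV_{j,b}V_j^c$ to $\partial_t\Gamma_{ab}^c$. The Gauss equation for the graph metric $g+2sV_j\otimes V_j$ shows that it contributes $2\nabla V_j\wedge\nabla V_j$ to the derivative of the $(0,4)$ curvature tensor. The term $-2\Ric$ gives Hamilton's equation for $\Rm$ and the Lichnerowicz heat equation for a Hessian. This proves \eqref{hess} and \eqref{curv}. The last claim follows by induction from \eqref{dy} and
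\[
[\Box,\nabla]X=\Rm*\nabla X+\nabla\Rm*X+V*\nabla V*X.\qedhere
\]
\end{proof}

We will also use a regularized system. Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $\epsilon\ge0$ put
\[
f(u)=e^{-2u}\chi(\epsilon e^{-2u}),\qquad\lambda=\sum_i\big(y_i-f(u_i)\big)\ge0,\qquad\cL=\Box+2\lambda,
\]
and consider
\begin{equation}\label{reg}
\partial_tg=-2\Ric+2\sum_iV_i\otimes V_i+2\lambda g,\qquad\Box u_i=-f(u_i).
\end{equation}
This is \eqref{flow} wherever $\epsilon Z\le1$. A fiber that becomes too small stops shrinking, and the base expands instead.

Uniformly in $\epsilon$, we have $f\ge0$, $-f'\le2e^{-2u}$ and $|f'|+|f''|\le Ce^{-2u}$. Therefore
\begin{equation}\label{lambda}
|d\lambda|\le Cn^{-1/2}Z|V|,\qquad|\nabla^2\lambda|\le Cn^{-1/2}Z\big(|\nabla V|+|V|^2\big).
\end{equation}
Bochner's formula gives
\begin{equation}\label{bochner}
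\cL|V|^2=-2|\nabla V|^2-2\sum_{i,j}\langle V_i,V_j\rangle^2-2\sum_if'(u_i)|V_i|^2\le-2|\nabla V|^2-\frac2l|V|^4+4Z|V|^2,
\end{equation}
and the chain rule gives
\begin{equation}\label{boxZ}
\Box Z=2\sum_iy_if(u_i)-4\sum_i\frac{y_i}{n_i}|V_i|^2,\qquad|\nabla Z|\le2n^{-1/2}Z|V|.
\end{equation}

\section{Geometry of regions with small fibers}

\subsection{A universal slope estimate}

We first replace the arbitrary constant in (T2) by a universal one. Maximum principle bounds for the slope of a warping function on smooth flows go back to \cite{AK04}; see also \cite{Ca}.

\begin{lem}\label{slope}
Let $n>20l$ and $\delta\ge0$. Consider a solution of \eqref{reg} for which $\{Z\le L,\ t\le T\}$ is compact. Suppose that, in this set, $|V|^2\le4lZ+\Lambda$ where $t=0$ and $|V|^2\le\delta Z^2$ where $Z=L$. Then $|V|^2\le4lZ+\delta Z^2+\Lambda$ on the whole set.
\end{lem}

\begin{proof}
By \eqref{boxZ}, $\Box Z\ge-\frac4nZ|V|^2$ and $\Box Z^2\ge-\frac{16}nZ^2|V|^2$. Put $w=|V|^2-4lZ-\delta Z^2$. Where $w>0$, both $4lZ$ and $\delta Z^2$ are less than $|V|^2$, so \eqref{bochner} gives
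\[
\Box w\le\Big(-\frac2l+\frac1l+\frac{20}n\Big)|V|^4<0.
\]
Thus a positive maximum of $w$ can only occur at $t=0$.
\end{proof}

Let $L\in[1,\infty]$. We call a warped spacetime \emph{$K$-tame up to level $L$} if (T1) holds for finite $c\le L$ and (T2), (T3) hold on $\{Z\le L\}$. In this case we only require the part $\{Z\le L\}$ of its initial slice to coincide with that of the data.

For the rest of this section, fix such a spacetime with closed data, and restrict to $t\le T$. Choose $\Lambda\ge A=A(T)$ so that \eqref{initial} holds, and put
\[
Y=Z+\Lambda,\qquad\cY=e^{4\Lambda t}Y,\qquad L'=\frac L{4A}.
\]
Apply Lemma \ref{slope} with $\delta=2A/L$, passing to the limit if $L=\infty$. Together with (T3), it gives
\begin{equation}\label{zero}
|V|^2\le5lY,\qquad|\Rm|\le KY\qquad\text{on }\{Y\le2L'\}.
\end{equation}

\subsection{Derivative estimates and global coordinates}

\begin{lem}\label{shi}
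On $\{Y\le L'\}$ we have $|\nabla^m\cR|\le C_mY^{1+m/2}$ for $0\le m\le4$. The same holds for $m>4$ with constants that also depend on the data.
\end{lem}

\begin{proof}
We use Shi's argument \cite{Shi}, with functions of $Y$ as cutoffs. The system is invariant under multiplying $g,t,\psi_i^2$ and $\Lambda^{-1}$ by a common constant, so we may assume that $Y=1$ at the point in question. On the compact set $\{Y\le2\}$, the quantities $y_i$, $|V|$, $|\Rm|$, $|\nabla Y|$ and $|\Box Y|$ are at most $C$, by \eqref{zero} and \eqref{boxZ}.

Suppose that on $\{Y\le a\}$, where $1<a\le2$, a tensor $X$ satisfies $|X|\le C$ and
\[
\Box|X|^2\le-2|\nabla X|^2+C,\qquad\Box|\nabla X|^2\le-2|\nabla^2X|^2+C(1+|\nabla X|^2).
\]
Put $Q=(8C^2+|X|^2)|\nabla X|^2$. The cross term in $\Box Q$ is at most
\[
8|X||\nabla X|^2|\nabla^2X|\le|\nabla X|^4+16|X|^2|\nabla^2X|^2,
\]
so $\Box Q\le-Q^2/C'+C'$. Let $\phi=\phi(Y)$ be a cutoff that equals $1$ for $Y\le\frac{1+a}2$ and vanishes for $Y\ge a$. Then $|\nabla\phi|+|\Box\phi|$ is bounded. At a positive maximum of $\phi^2Q$ with $t>0$, we obtain
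\[
0\le\phi^2\,\Box(\phi^2Q)\le-(\phi^2Q)^2/C'+C''(1+\phi^2Q).
\]
At $t=0$ we use \eqref{initial}. Hence $\nabla X$ is bounded on $\{Y\le\frac{1+a}2\}$.

By \eqref{bochner} and \eqref{hess}, this applies to $X=V$, and so bounds $\cR$. It then applies successively to $X=\nabla^m\cR$, since by weight $\Box\nabla^{m+1}\cR$ is at most linear in $\nabla^{m+1}\cR$.
\end{proof}

The constants just obtained do not depend on the $n_i$. We now take $n$ large compared with them.

\begin{prop}\label{outflow}
If $n\ge n_0(k,l,K)$, then on $\{Y\le L'\}$,
\begin{equation}\label{out}
\partial_t\log\cY\ge\frac Yl,\qquad|\Delta u_i|+|\nabla\log Y|^2+|\Delta\log Y|\le\frac{CY}{\sqrt n}.
\end{equation}
Following $\partial_t$ backward identifies $\{\cY<L'\}$ with a relatively open subset of $B^\circ\times[0,T]$. For $a<L'$, the set $\{\cY\le a\}$ is compact, and if it contains $(x,t)$ then it contains $\{x\}\times[0,t]$.
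\end{prop}

\begin{proof}
We have $|\Delta u_i|=n_i^{-1/2}|\dv V_i|\le Cn^{-1/2}Y$ and $|du_i|^2\le CY/n$. This gives the second inequality. Since $\sum y_i^2\ge Z^2/l\ge(Y^2-2\Lambda Y)/l$,
\[
\partial_tY=2\sum_iy_i(y_i-\Delta u_i)\ge\Big(\frac2l-\frac C{\sqrt n}\Big)Y^2-4\Lambda Y,
\]
which gives the first. A backward integral curve of $\partial_t$ that starts in the compact set $\{\cY\le a\}$ therefore stays in it, and so reaches $t=0$. The map that sends a point to the initial point of its curve, paired with its time, is an injective local diffeomorphism.
\end{proof}

For a tame flow $L'=\infty$, so these coordinates cover the entire spacetime. They do not depend on $\Lambda$ or $T$. Convergence of spacetimes will mean smooth convergence in these coordinates on compact subsets of the limit.

\section{Warped Ricci flow through singularities}

\subsection{Compactness}

\begin{prop}\label{compact}
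Let $n\ge n_0(k,l,K)$. Let $\cB^j$ be $K$-tame up to level $L_j\to\infty$, with the same closed data and the same constants $A(T)$. Then a subsequence converges to a $K$-tame flow with these data.
\end{prop}

\begin{proof}
Fix $T$ and $a$, and let $j$ be large. On $\{\cY_j\le a\}$, Lemma \ref{shi} bounds every $\nabla^m\cR$ independently of $j$. Integrating the evolution equations along the segments $\{x\}\times[0,t]$, we see that $g_j$ is uniformly equivalent to the initial metric there. In the same way, $g_j$ and the functions $u_i$ have uniform bounds of all orders with respect to the initial metric.

Extend $\max(\cY_j^{-1},a^{-1})$ by the constant $a^{-1}$ to $B^\circ\times[0,T]$. The resulting functions are uniformly Lipschitz. After passing to a diagonal subsequence, they converge for every $a$ to $\max(w,a^{-1})$, where $w\ge0$ is continuous and nonincreasing in $t$. After passing to a further subsequence, the solutions converge smoothly on $\Omega=\{w>0\}$, which contains $B^\circ\times\{0\}$.

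The limit satisfies \eqref{flow}, (T2), (T3) and $\cY=1/w$. The set $\{w\ge a^{-1}\}$ is closed in the compact set $\{Y(\cdot,0)\le a\}\times[0,T]$, which proves (T1). Finally, take a diagonal subsequence as $T\to\infty$. The limits are compatible, because $(x,t)\in\Omega$ exactly when $Z_j$ is defined and uniformly bounded on $\{x\}\times[0,t]$ for large $j$.
\end{proof}

\subsection{The regularized flows}

Fix a smooth even convex function $\zeta$ with $\zeta=\frac34$ on $[-\frac12,\frac12]$ and $\zeta(s)=|s|$ for $|s|\ge1$. Given closed data and a small $\epsilon>0$, replace $\psi_i$ by
\[
r_i\,\zeta(\psi_i/r_i),\qquad r_i=\sqrt{(n_i-1)\epsilon}.
\]
The new functions are positive on $B$ and satisfy $y_i\le2/\epsilon$. The data change only where $Z\ge1/\epsilon$. The slopes do not increase, so $|V|^2\le4lZ+\Lambda$ with $\Lambda$ independent of $\epsilon$.

In case (b) we need the following additional preparation. Let $\kappa$ denote the Gauss curvature.

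\begin{lem}\label{primitive}
In case (b), the regularized data can be changed inside $\{Z>1/\epsilon\}$, keeping the properties above, so that the base is a closed oriented surface carrying a $1$-form $\alpha$ with
\[
\kappa\le*d\alpha,\qquad|\kappa|+2|\alpha|^2\le C_0Z+\Lambda.
\]
Here $C_0$ is an absolute constant and $\Lambda$ is independent of $\epsilon$.
\end{lem}

\begin{proof}
If $B\ne\Sp^2$, the mean value $\bar\kappa$ is nonpositive. We make no change, and solve $d\alpha=(\kappa-\bar\kappa)\,dA$.

Suppose that $B=\Sp^2$ and, say, $\psi_1(p)=0$. We insert a small handle at $p$. Write $g=e^{2\omega}|dz|^2$ near $p$, with $z(p)=0$ and $\omega(p)=0$, and let $\theta=\arg z$. On $B\setminus\{p\}$ the form $\kappa\,dA$ has a primitive $\beta$. By Gauss--Bonnet, the closed form $\beta+*d\omega$ has period $-4\pi$ around $p$. After subtracting an exact form, we may assume that $\beta=-*d\omega-2\,d\theta$ near $p$.

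Fix once and for all a punctured torus $(\Sigma,g_\Sigma)$ whose end is the Euclidean region $\{|z|\ge1\}$. Its total curvature is $-4\pi$, so its curvature form has a primitive $\beta_\Sigma$ equal to $-2\,d\theta$ on the end.

Let $\xi=\xi(|z|/\sqrt\epsilon)$ be a cutoff that vanishes for $|z|\le2\sqrt\epsilon$ and equals $1$ for $|z|\ge3\sqrt\epsilon$. Replace $\omega$ by $\xi\omega$ and $u_i$ by $u_i(p)+\xi(u_i-u_i(p))$. If $\psi_i(p)=0$, then $|\psi_i|\le6\sqrt\epsilon\le r_i/2$ on $\{|z|\le3\sqrt\epsilon\}$ for large $n$. In that case the regularized $u_i$ was already constant there, with $y_i>1/\epsilon$. The other $u_i$ keep uniformly bounded gradients.

Now replace $\{|z|<\sqrt\epsilon\}$ by the compact part of $(\Sigma,\epsilon g_\Sigma)$, extending the $u_i$ as constants. Define $\alpha$ to be $\beta_\Sigma$ on the handle, $-*d(\xi\omega)-2\,d\theta$ on the coordinate annulus, and $\beta$ elsewhere. Then $*d\alpha=\kappa$. Near $p$, reading $z=0$ on the handle, we have for small $\epsilon$
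\[
|\kappa|+2|\alpha|^2\le\frac{C_0}{\epsilon+|z|^2}+\Lambda,\qquad y_1\ge\frac{n_1-1}{r_1^2+4|z|^2}\ge\frac1{\epsilon+|z|^2}.
\]
Away from $p$, both $\kappa$ and $\alpha$ are bounded independently of $\epsilon$.
\end{proof}

The terms $f$ and $\lambda$ have order zero, so DeTurck's trick gives a solution of \eqref{reg} on a maximal time interval, starting from these data on a closed base. By the maximum principle, $u_i$ stays bounded above and $y_i\le2/\epsilon$. Lemma \ref{slope}, with $L>2l/\epsilon$ and $\delta=0$, gives
\begin{equation}\label{regslope}
|V|^2\le5lY,\qquad Y=Z+\Lambda.
\end{equation}
It remains to estimate the curvature of the base.

\subsection{Two-dimensional bases}

The form $\alpha$ plays the role of the gradient of the curvature potential in Hamilton's work on surfaces \cite{Ham}.

\begin{prop}\label{surface}
In case (b), the regularized flow satisfies $|\Rm|\le K_0(l)Z+A(T)$ for $t\le T$, as long as it exists, with $A(T)$ independent of $\epsilon$.
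\end{prop}

\begin{proof}
Put $\sigma=\sum_i\big((\dv V_i)V_i-\nabla_{V_i}V_i\big)-d\lambda$. The variation formula for the Gauss curvature gives
\begin{align}
\partial_t(\kappa\,dA)&=(\Delta\kappa+\dv\sigma)\,dA,\label{conserve}\\
\cL\kappa&=2\kappa^2-2\kappa|V|^2+2\sum_i\det\nabla V_i-\Delta\lambda.\label{gauss}
\end{align}
Evolve $\alpha$ by the linear equation $\partial_t\alpha=-(dd^*+d^*d)\alpha+*\sigma$. By \eqref{conserve}, the function $\rho=\kappa-*d\alpha$ solves $\partial_t(\rho\,dA)=\Delta\rho\,dA$, so it stays nonpositive. In particular $\kappa_+^2\le2|\nabla\alpha|^2$. Bochner's formula gives
\[
\cL|\alpha|^2\le-2|\nabla\alpha|^2+2|\alpha||\sigma|.
\]
For large $n$, \eqref{lambda} implies $|\sigma|\le|V|(|\nabla V|+Z)$ and $|\Delta\lambda|\le Z(|\nabla V|+|V|^2)$.

Let $N=80l^2$ and $Q_\pm=\pm\kappa+2|\alpha|^2+N|V|^2$. Consider a point where $\pm\kappa\ge0$. There the term $\pm2\kappa^2$ from \eqref{gauss} is absorbed by $-4|\nabla\alpha|^2$, and $|2\det\nabla V_i|\le|\nabla V_i|^2$. Using \eqref{bochner} and \eqref{regslope}, we obtain
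\begin{align*}
\cL Q_\pm&\le-(2N-1)|\nabla V|^2+4|\alpha||V|(|\nabla V|+Z)+Z|\nabla V|+(4N+1)Z|V|^2\\
&\le\frac8N|\alpha|^2|V|^2+C'Y^2\le\frac Y{4l}Q_\pm+C'Y^2,
\end{align*}
where $C'=C'(l)$. On the other hand, for $n\ge20l^2$, \eqref{boxZ} gives
\[
\cL Y\ge2\sum_iy_i^2-\frac{20l}nY^2\ge\frac{Y^2}l-4\Lambda Y,\qquad\cL Y^{1/2}\ge\Big(\frac Y{2l}-2\Lambda\Big)Y^{1/2}.
\]
Put $\Theta=aY+be^{2\Lambda t}Y^{1/2}$, where $a=2lC'+C_0+5lN+1$ and $b=16la\sqrt\Lambda$. Initially $Q_\pm<\Theta$, and
\[
\cL\Theta-\frac Y{4l}\Theta\ge\frac{3a}{4l}Y^2-4a\Lambda Y+\frac b{4l}Y^{3/2}>C'Y^2.
\]
Thus $\max(Q_+,Q_-)$ cannot have a first contact with $\Theta$. It follows that $|\kappa|\le(a+1)Y+b^2e^{4\Lambda T}$, and $a$ depends only on $l$.
\end{proof}

\subsection{Bases of arbitrary dimension}

The next estimate is an analogue of the preservation of quadratic pinching under mean curvature flow \cite{Hu}.

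\begin{prop}\label{thin}
In case (c), the regularized flow satisfies $|\Rm|\le Z$ as long as it exists, provided $n\ge n_0(k)$ and $\epsilon$ is small.
\end{prop}

\begin{proof}
We may assume $k\ge2$. Write $y=Z$, $H=\nabla V$ and $\gamma=1-1/k$. Fix $c>1$ with $\gamma c^2<1$, and put $\mu=cy-|V|^2$. We claim that, for a small $\delta=\delta(k)>0$, the inequalities
\begin{equation}\label{cone}
|H|<\delta\mu,\qquad|\Rm|<\sqrt{2\gamma}\,c^3\delta^2y
\end{equation}
are preserved. They hold initially for large $n$, since the regularized data satisfy $|V|^2\le\frac n{n-1}y$ and $|H|+|\Rm|\le Cn^{-1/4}y$.

We have $|H\wedge H|^2=2(|H|^4-\operatorname{tr}H^4)\le2\gamma|H|^4$. The Lichnerowicz term in $\frac12\Box|H|^2$ is $2R_{abcd}H_{ad}H_{bc}=\langle\Rm,H\wedge H\rangle$. The term $2V\otimes V$ in $\partial_tg$ can only decrease the norms of fixed covariant tensors. Hence the computation of Lemma \ref{evol}, together with \eqref{lambda}--\eqref{boxZ}, gives the following as long as the weak form of \eqref{cone} holds:
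\begin{align*}
\cL|H|&\le\big(\sqrt{2\gamma}\,|\Rm|+2y-2|V|^2\big)|H|+Cn^{-1/2}y^2,\\
\cL|\Rm|&\le C|\Rm|^2+2\sqrt{2\gamma}\,|H|^2+Cn^{-1/2}y^2,\\
\cL y&\ge2y^2-Cn^{-1}y^2,\\
\cL\mu&\ge2|H|^2+2(y-|V|^2)^2+2(c-1)y^2-Cn^{-1}y^2.
\end{align*}
The first two inequalities are understood where the tensor in question is nonzero.

Consider a first point at which \eqref{cone} fails. If equality holds in the second inequality, then
\[
y^{-2}\cL\big(\sqrt{2\gamma}\,c^3\delta^2y-|\Rm|\big)\ge2\sqrt{2\gamma}\,c^2(c-1)\delta^2-C\delta^4-Cn^{-1/2}.
\]
The right side is positive if $\delta$ is small and then $n$ is large, which is impossible at a first zero.

Suppose that equality holds in the first inequality. Since $\cL\mu>0$, we cannot have $\mu=0$, so $H\ne0$. Put $P=|V|^2/y$ and $m=\mu/y=c-P$. Using the identity $(1-P)^2+(c-1)-m(1-P)=(c-1)P$, we find
\[
y^{-2}\cL(\delta\mu-|H|)\ge2\delta\big[(c-1)P+\delta^2m(m-\gamma c^3)\big]-Cn^{-1/2}.
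\]
Now $m(m-\gamma c^3)\ge c^2(1-\gamma c^2)-2cP$. If $2c\delta^2\le c-1$, the right side is therefore at least $2\delta^3c^2(1-\gamma c^2)-Cn^{-1/2}$. This is positive for large $n$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
In case (a) the base is flat. In the other cases we use Propositions \ref{surface} and \ref{thin}. For fixed $\epsilon$, the quantities $u_i$, $V$ and $\Rm$ are thus bounded on finite time intervals. Since $f$ and $\lambda$ are smooth functions of the $u_i$, the argument of Lemma \ref{shi}, without cutoffs, bounds all derivatives by constants depending on $\epsilon$. The regularized flow therefore exists for all time.

Its open subset $\{Z<1/\epsilon\}$ solves \eqref{flow} and is $K_0$-tame up to level $1/(2\epsilon)$, with constants independent of $\epsilon$. Proposition \ref{compact} gives the desired flow as $\epsilon\to0$. The constants $A(T)$ depend on the data only through $\Lambda$. Along a smoothly convergent sequence of data, the isothermal coordinates and primitives in Lemma \ref{primitive} can be chosen with uniform bounds, so $\Lambda$ can be chosen uniformly as well.
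\end{proof}

\section{Uniqueness of tame flows}

\subsection{The difference of two flows}

Consider two $K$-tame flows whose closed data are defined on the same base $B$. Primes refer to the second flow. Fix $T$, and choose one $\Lambda$ as in Section 3 that works for both. By Proposition \ref{outflow}, the flows are defined up to time $T$ on open subsets $\Omega,\Omega'\subset B\times[0,T]$.

On $\Omega\cap\Omega'$, let $S=\nabla-\nabla'$. We consider the following tensors $X$, with weights $w=w(X)$:
\[
\begin{array}{c|ccccc|c}
&\multicolumn{5}{c|}{\text{ODE type}}&\text{PDE type }(m=0,1,2)\\\hline
X&g-g'&u_i-u_i'&V-V'&S&\nabla S&\nabla^m\cR-\nabla'^m\cR'\\
w&0&0&1&1&2&m+2
\end{array}
\]
Define $D=\max_XY^{-w/2}|X|$, where the norms and $Y$ come from the first flow.

\begin{lem}\label{difference}
There is $C_*=C_*(k,l,K)$ such that the following hold wherever $D\le\frac12$ and $X\ne0$.
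\begin{enumerate}[(i)]
\item If $X$ is of ODE type, then $\partial_t|X|\le C_*DY^{1+w/2}$.
\item If $X$ is of PDE type, then $\Box|X|\le C_*DY^{1+w/2}$ and $\partial_t|X|\le C_*Y^{1+w/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
Where $D\le\frac12$, we have $\frac12g\le g'\le\frac32g$, $Y'\le eY$ and $|y_i-y_i'|\le CDY$. Hence \eqref{zero} and Lemma \ref{shi} bound the tensors of both flows in terms of $g$ and $Y$. If $P$ is a polynomial of weight $v$ in $y,V,\cR,\nabla\cR,\nabla^2\cR$, then changing one factor at a time gives
\begin{equation}\label{poly}
|P-P'|\le CDY^{v/2}.
\end{equation}
Since $|\partial_tg|\le CY$, the time dependence of the norm contributes at most $CY|X|$ in each inequality.

For the first four tensors, (i) follows from Lemma \ref{evol} and \eqref{poly}. For the fifth, let $P$ be the time derivative of the connection. Then
\[
\partial_t\nabla S=(\nabla P-\nabla'P')+S*P+S*P',
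\]
and \eqref{poly} applies to $\nabla P$, which has weight $4$.

For (ii), write $X=J-J'$ with $J=\nabla^m\cR$, and let $P=\Box J$. Then $\Box X=P-P'+(\Delta-\Delta')J'$, where
\[
(\Delta-\Delta')J'=(g^{-1}-g'^{-1})*\nabla'^2J'+S*\nabla'J'+\nabla S*J'+S*S*J'.
\]
By Lemma \ref{evol}, \eqref{poly} applies to $P$. Since $m+2\le4$, Lemma \ref{shi} bounds the derivatives of $J'$ that occur. Thus $|\Box X|\le CDY^{1+w/2}$, and Kato's inequality gives the first claim. The second follows by estimating $\partial_tJ=\Delta J+P$ and $\partial_tJ'$ separately.
\end{proof}

\subsection{The comparison theorem}

We now fix the exponent, and only afterwards the dimension. Put
\[
E=l(2C_*+10),\qquad\Omega_\delta=\big\{(x,t)\in\Omega:\ \delta\cY^E\le\tfrac12\big\}\quad(\delta>0).
\]
By Proposition \ref{outflow}, $\Omega_\delta$ is compact and contains the past of each of its points along $\partial_t$.

\begin{thm}\label{compare}
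Let $n\ge n_0(k,l,K)$. Suppose that the initial slice of $\Omega_\delta$ lies in $\Omega'$ and that $D<\delta\cY^E$ on it. Then $\Omega_\delta\subset\Omega'$, and $D<\delta\cY^E$ on all of $\Omega_\delta$.
\end{thm}

\begin{proof}
For $0\le w\le4$ put $\Theta_w=\delta\cY^EY^{w/2}$. By \eqref{out}, $\partial_t\log Y\ge-4\Lambda\ge-4Y$. Hence
\[
\partial_t\log\Theta_w\ge\Big(\frac El-8\Big)Y,\qquad\frac{|\Delta\Theta_w|}{\Theta_w}\le\frac{C(E+2)^2}{\sqrt n}\,Y.
\]
Because $E$ does not depend on $n$, we can choose $n_0$ so that
\begin{equation}\label{barrier}
\partial_t\Theta_w>2C_*Y\Theta_w,\qquad\Box\Theta_w>2C_*Y\Theta_w.
\end{equation}

The set of times $s$ for which the conclusion holds on $\Omega_\delta\cap\{t\le s\}$ is an interval containing $0$. It is open in $[0,T]$, by compactness. Suppose that it equals $[0,s)$, where $s\le T$.

If $(x,s)\in\Omega_\delta$, then $Y'(x,t)\le eY(x,t)$ is bounded for $t<s$. Condition (T1) for the second flow implies that $(x,s)\in\Omega'$. By continuity, $D\le\delta\cY^E\le\frac12$ on $\Omega_\delta\cap\{t\le s\}$. There must therefore be a point $(x,s)\in\Omega_\delta$ and a tensor $X$ in our list with $|X|=\Theta_w$ at that point. Since $\{x\}\times[0,s]\subset\Omega_\delta$, we have
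\begin{equation}\label{contact}
\partial_t|X|\ge\partial_t\Theta_w\qquad\text{at }(x,s).
\end{equation}

\textbf{Case One:} $X$ is of ODE type. Lemma \ref{difference} gives $\partial_t|X|\le C_*Y\Theta_w$. This contradicts \eqref{barrier} and \eqref{contact}.

\textbf{Case Two:} $X$ is of PDE type and $\delta\cY^E<\frac12$ at $(x,s)$. Then $x$ is an interior point of the time-$s$ slice of $\Omega_\delta$, so $\Box|X|\ge\Box\Theta_w$ there. Lemma \ref{difference} gives $\Box|X|\le C_*Y\Theta_w$, which contradicts \eqref{barrier}.

\textbf{Case Three:} $X$ is of PDE type and $\delta\cY^E=\frac12$ at $(x,s)$. Here $\Theta_w=\frac12Y^{w/2}$, so the last estimate of Lemma \ref{difference} reads $\partial_t|X|\le2C_*Y\Theta_w$. This again contradicts \eqref{barrier} and \eqref{contact}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
If the data agree, then $D=0$ initially, and Theorem \ref{compare} applies for every $\delta>0$. The sets $\Omega_\delta$ exhaust $\Omega$ as $\delta\to0$. Hence $\Omega\subset\Omega'$ and $D=0$ on $\Omega$. Exchanging the two flows and letting $T\to\infty$ proves (i).

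For (ii), we may assume that $\eta>0$ is small, since otherwise the assertion is vacuous for large $C$. Then one $\Lambda$ works for both flows. As $\psi_i\ge Y^{-1/2}$, the initial difference satisfies $D\le C'\eta Y^{1/2}$ wherever $\eta Y^{1/2}\le\frac12$, with $C'\ge1$ depending on the data. Since $Y\ge1$, the hypothesis of Theorem \ref{compare} holds with $\delta=2C'\eta$. Its conclusion gives (ii), because $\cY\le\Lambda e^{4\Lambda T}(1+Z)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{surgery}]
By Proposition \ref{compact}, every subsequence has a further subsequence converging to a $K$-tame flow with the given data. By Theorem \ref{unique}, all of these limits coincide.
\end{proof}

The same argument shows that the regularized flows of Section 4 converge as $\epsilon\to0$, without passing to a subsequence.

\section{Properties of the canonical flow}

We finish by showing that the canonical flow extends the classical one, and that it keeps the basic estimates expected of a Ricci flow through singularities.

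\begin{prop}
Let $n\ge n_0(k,l,K)$, and consider a $K$-tame flow with closed data.
\begin{enumerate}[(i)]
\item If the fibers are round spheres and the data come from a smooth invariant metric on a closed manifold, then up to the first singular time the flow is the classical Ricci flow on the union of the principal orbits.
\item The scalar curvature of $G$ satisfies $R_G\ge\inf R_G(\cdot,0)$.
\item We have $\psi_i^2\le\max\psi_i^2(\cdot,0)-2(n_i-1)t$. In particular the flow becomes extinct in finite time.
\item In each time slice, the $G$-volume of $\{\min_i\psi_i\le r\}$ is at most $C'r^{n/2}$ for $0<r\le1$, where $C'$ depends on the flow but not on $t$ or $r$.
\end{enumerate}
\end{prop}

\begin{proof}
On a compact time interval $[0,T]$, the classical flow has bounded curvature and bounded slopes. Its base is totally geodesic, so it satisfies (T1)--(T3) on that interval. Sections 3 and 5 only involve times $t\le T$, and (i) follows.

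Fix $T$. By \eqref{out}, the proper function $\cY^2$ satisfies $\Box\cY^2>0$. By Lemma \ref{shi}, $|R_G|\le C'Y$. Since $\Box R_G\ge0$, the function $R_G+\delta\cY^2$ attains its minimum, and does so at $t=0$. Letting $\delta\to0$ proves (ii).

By \eqref{out} again, $\partial_tu_i\le\frac12\partial_t\log\cY$, so $\psi_i^2\le C'\cY$. Also $\Box\psi_i^2\le-2(n_i-1)$. Thus $\psi_i^2+2(n_i-1)t-\delta\cY^2$ attains its maximum at $t=0$, which proves (iii).

Finally, take $T$ beyond the extinction time. We have $\partial_t\log d\mathrm{vol}_g\le CY\le Cl\,\partial_t\log\cY$, so $d\mathrm{vol}_g\le\cY^{Cl}\,d\mathrm{vol}_{g(0)}$. By (iii) all the $\psi_i$ are bounded above, and hence $\prod\psi_i^{n_i}\le C'Y^{-n/2}$. On the set in (iv) we have $Y\ge r^{-2}$. The claim follows by integrating over $B^\circ$, once $n\ge4Cl$.
\end{proof}

We do not claim that the time slices have smooth completions after the first singular time, and uniqueness shows that this cannot be required. On $\Sp^1\times\Sp^n\times\Sp^n$, the identity $\psi_1=\psi_2$ is preserved by the canonical flow. If such a flow survives a neckpinch, then both spheres collapse together at every end of a later time slice, and no such end closes up as a smooth singular orbit.

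\end{document}
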